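# Folkman numbers are nearly exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Folkman number $f(k;r)$ is the least order of a $K_{k+1}$-free graph in which every $r$-colouring of the edges contains a monochromatic $K_k$. We prove that $f(k;2)\le 2^{O(k\log k)}$, and that $f(k;r)=2^{k^{1+o(1)}}$ for every fixed $r\ge2$. The best previous upper bound was $2^{O(k^3)}$.

## 1. Introduction

Write $G\to(K_k)_r$ if every $r$-colouring of $E(G)$ contains a monochromatic $K_k$. Let $f(k;r)$ be the least order of a $K_{k+1}$-free graph with this property. Answering a question of Erdős and Hajnal, Folkman [6] proved that $f(k;2)$ is finite, and Nešetřil and Rödl [9] did so for all $r$. Their bounds are of tower type.

Rödl, Ruciński and Schacht [10] used random graphs and containers to prove $f(k;r)\le 2^{O(k^4\log k+k^3r\log r)}$. Hàn, Retter, Rödl and Schacht [8] obtained a comparable bound for graphs whose copies of $K_k$ form a hypergraph of prescribed girth. To my knowledge, the best bound so far, even for $r=2$, is that of Balogh and Samotij [3]:
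$$f(k;r)\le 2^{O(k^3r\log r)}.$$
The lower bound is $f(k;r)\ge R(k)\ge 2^{k/2}$, where $R(k)$ is the Ramsey number. It is asked in [10] whether $\log f(k;2)$ is linear in $k$. We show that it is, up to a logarithmic factor.

**Theorem 1.** There is an absolute constant $C$ such that $f(k;2)\le k^{Ck}$ for all $k\ge2$.

**Theorem 2.** For every $r\ge2$ and $\gamma>0$ there is $C$ such that $f(k;r)\le 2^{Ck^{1+\gamma}}$ for all $k\ge 2$.

Thus $\log f(k;r)=k^{1+o(1)}$ for every fixed $r$. Whether the factor $\log k$ can be removed from the exponent in Theorem 1 remains open.

Graphs with sparsely overlapping cliques cannot give these bounds. Suppose that every edge of an $n$-vertex graph lies in at most $n$ copies of $K_k$, as in [8]. By the Lovász Local Lemma, such a graph is Ramsey for $K_k$ only if $n\ge 2^{(1/2-o(1))k^2}$. Our graphs are instead built recursively over finite fields, and we use no containers. The proof of Theorem 1 is self-contained. Theorem 2 uses the Nešetřil–Rödl theorem for one clique size, which is independent of $k$.

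**Conventions.** Logarithms are binary, and $|G|$ is the order of $G$. The *density* of $S\subseteq V$ is $|S|/|V|$. A *colouring* is always an edge colouring, and a single vertex is a $K_1$ of every colour. A *labelling* is a proper vertex colouring. A graph is *$\chi$-balanced* if its order and $\chi$ are powers of $2$ and it has a labelling with $\chi$ classes of equal size. The blow-up $G[L]$ replaces each vertex by an independent $L$-set, called its *cluster*, and each edge by a complete bipartite graph.

## 2. Two ways to combine graphs

For an element $s$ of a finite field $\mathbb F$, put $e_s=(1,s,s^2)$. Any three or fewer distinct vectors $e_s$ are linearly independent.

**Lemma 3.** Let $S\subseteq\mathbb F$. For $s\in S$, let $G_s$ be a graph on $V$ with a labelling $i_s:V\to\mathbb F$. For each $s\in S$ and $u\in\mathbb F^3$, place a copy of $G_s$ on
$$\{(v,\,u+i_s(v)e_s):v\in V\}\subseteq V\times\mathbb F^3 .$$
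For each $s$, these copies partition $V\times\mathbb F^3$. In the union of all the copies, every clique with at least two vertices is a clique of exactly one copy.

*Proof.* The first statement is clear. Along an edge of a copy of $G_s$, the second coordinate changes by a nonzero multiple of $e_s$. So an edge determines $s$, and hence its copy. The three changes around a triangle sum to zero, so by linear independence they have the same $s$. Hence all edges of a clique have the same $s$ and lie in one copy. ∎

The next lemma combines blow-ups of $G$ so that their clusters sample the vertex set well. The order grows by a factor that depends only polylogarithmically on $|G|$, which is essential for Theorem 1.

**Lemma 4.** Let $G$ be $\chi$-balanced with $2^n$ vertices, and let $L\ge2$ be a power of $2$. There is a $\chi L$-balanced graph $G^*$ with
$$|G^*|\le |G|\cdot L\cdot\big(2\chi L^2(n+1)\big)^3$$
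that is the union of a family of copies of $G[L]$ and has the following properties.

**(a)** Every clique with at least two vertices is a clique of exactly one copy in the family.

**(b)** Let $g:V(G^*)\to[0,1]$ have mean $\bar g$. If $C$ is a uniformly random cluster of a uniformly random copy in the family, and $g(C)$ is the mean of $g$ on $C$, then $\mathbb E\,(g(C)-\bar g)^2\le 14/L$.

*Proof.* Identify $V=V(G)$ with $\mathbb F_2^n$ so that the label classes are the cosets of a subspace $V_0$. Let $\Lambda$ be a binary vector space of size $L$. Let $\mathbb F$ have order $Q$, the least power of $2$ that is at least $\chi L^2(n+1)$. Choose an $\mathbb F_2$-linear map $\iota:V\times\Lambda\to\mathbb F$ with kernel $V_0\times\{0\}$.

Independently for each $s\in\mathbb F$, choose a uniform linear map $A_s:\Lambda\to V$ and a uniform $\mu_s\in\mathbb F\setminus\{0\}$. Define $G_s\cong G[L]$ on $V\times\Lambda$ by giving $v$ the cluster $\{(v+A_s\lambda,\lambda):\lambda\in\Lambda\}$. Then $\iota$ is a labelling of every $G_s$. Let $G^*$ be the graph from Lemma 3 with $S=\mathbb F$ and $i_s=\mu_s\iota$. It has the stated order and satisfies (a), and $\iota$ shows that it is $\chi L$-balanced.

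For fixed $s$, the clusters of the copies of $G_s$ are exactly the cosets of
$$B_s=\{(A_s\lambda,\ \lambda,\ \mu_s\iota(A_s\lambda,\lambda)e_s):\lambda\in\Lambda\}.$$
Consider a nonzero binary functional $\psi(v,\lambda,u)=\alpha(v)+\beta(\lambda)+\operatorname{Tr}(\zeta\cdot u)$. We claim that, for all but at most two values of $s$, it vanishes on $B_s$ with probability at most $2/L$.

- If $\zeta=0$ and $\alpha=0$, it never vanishes on $B_s$.
- If $\zeta=0$ and $\alpha\ne0$, then $\alpha A_s+\beta$ is a uniform functional on $\Lambda$.
- If $\zeta\neq0$, then $\zeta\cdot e_s\ne0$ for all but at most two $s$. Fix such an $s$ and fix $A_s$. The map $\lambda\mapsto\iota(A_s\lambda,\lambda)$ is injective, so a uniform $\mu_s\in\mathbb F$ would give a uniform functional on $\Lambda$. Excluding $\mu_s=0$ at most doubles the probability.

By Chernoff's bound, $\psi$ vanishes on more than $2+12Q/L$ of the $B_s$ with probability at most $2^{-12Q/L}$. There are at most $2^nQ^4\le 2^{9Q/L}$ functionals, since $n\le Q/L$ and $\log Q\le2\sqrt Q\le 2Q/L$. So we can fix the choices so that each nonzero $\psi$ vanishes on at most a $14/L$ fraction of the $B_s$. (This is the usual argument for random abelian Cayley graphs; compare [1].) By Parseval's identity,
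$$\mathbb E\,(g(C)-\bar g)^2=\sum_{\psi\ne0}\hat g(\psi)^2\,\Pr_s(\psi|_{B_s}=0)\le 14/L.\qquad∎$$

Applying (b) to an indicator function gives the following.

> **(1)** For every set of density at least $\theta$ in $G^*$, there is a copy of $G[L]$ in which the set misses at most a $14/(L\theta^2)$ fraction of the clusters.

Take $G$ to be $K_k$, padded with isolated vertices so that its order is a power of $2$ below $2k$, and take $L>28k/\theta^2$. This gives a polynomial bound of the kind proved by Dudek and Rödl [5].

**Corollary 5.** For $k\ge2$ and $0<\theta\le1$, there is a $K_{k+1}$-free graph in which every set of density at least $\theta$ contains a $K_k$. Its order is a power of $2$ and is at most $(k/\theta)^{O(1)}$.

## 3. Two colours

We pass from $K_m$ to $K_{2m}$ as follows. If two sets are both rich in red copies of $K_m$, then almost all edges between them must be blue. We build a graph with clique number $2m$ that contains a random $K_{2m}$, each edge of which is a typical edge between two such sets. That clique is then blue.

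Let $M$ be a sufficiently large absolute constant, and put $\delta_k=k^{-Mk}$. Theorem 1 follows from the next statement.

**Proposition 6.** For every $k\ge2$ there is a $K_{k+1}$-free, $\chi_k$-balanced graph $G_k$ with
$$\chi_k\le\delta_k^{-40},\qquad |G_k|\le\delta_k^{-1600},$$
such that $G_k-\Delta\to(K_k)_2$ for every vertex set $\Delta$ of density at most $\delta_k$.

Take $G_2=K_2$. For $k\ge3$, put $m=k/2$ if $k$ is even and $m=k-1$ if $k$ is odd. Write $\delta=\delta_k$. We construct $G_k$ from $G_m$ with
$$\chi_k\le\delta^{-10}\chi_m,\qquad |G_k|\le\delta^{-400}|G_m|.\tag{2}$$
The terms of the resulting sequence $k,m,\dots,2$ sum to at most $4k$, so (2) gives the stated bounds.

### 3.1. Construction

Let $L$ be the least power of $2$ with $L\ge\delta^{-8}$. Let $\Omega=G_m^*$ be given by Lemma 4, and put $N=|\Omega|$ and $q=\chi_mL$. The graph $\Omega$ is $K_{m+1}$-free and has a labelling $i:V(\Omega)\to\mathbb F_q$ with equal classes. Since $14/(L\delta^6)\le\delta_m$, statement (1) and induction give:

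> **(3)** Every subset of $V(\Omega)$ of density at least $\delta^3$ induces a graph that is Ramsey for $K_m$ in two colours.

Corollary 5 provides two graphs of order $k^{O(1)}$:

- a $K_{k+1}$-free graph $F$ in which every set of density at least $1/2$ contains a $K_k$;
- a triangle-free graph $H$ in which every set of density at least $1/|F|$ contains an edge.

Regard $V(F)$ as a subset of $\mathbb F_q$, and order it arbitrarily. For $x\in V(F)$, let $D(x)$ be the set of all neighbours of $x$ if $k$ is even, and the set of earlier neighbours of $x$ if $k$ is odd.

For each $x\in V(F)$, take a *part* $Z_x$, a separate copy of $V(\Omega)\times\mathbb F_q^3$. For $y\in V(F)$, a *$y$-line* in a part is a set $\{(v,u+i(v)e_y):v\in V(\Omega)\}$. For each $y\in D(x)$, place a copy of $\Omega$ on every $y$-line of $Z_x$. By Lemma 3, each part is $K_{m+1}$-free.

Associate with $u=(u_0,u_1,u_2)$ the affine function $u(t)=u_1-tu_0$, so that $e_y(t)=y-t$. For each edge $xy$ of $F$, join $(v,u)\in Z_x$ to $(v',u')\in Z_y$ if
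$$u(y)=u'(x).\tag{4}$$
Call the resulting graph $\Gamma$. The value $u(y)$ is constant on every $y$-line. So the edges between $Z_x$ and $Z_y$ split into complete bipartite *blocks*, each joining a $y$-line of $Z_x$ to an $x$-line of $Z_y$.

Now define $G_k$.

- If $k$ is even, take one copy of $\Gamma$ for each vertex of $H$. For each edge of $H$ and each $x\in V(F)$, completely join the two corresponding copies of $Z_x$.
- If $k$ is odd, take one copy of $\Gamma$. For each $x$, add an independent part $Z'_x$ of size $|Z_x|$, completely joined to $Z_x$.

**Size.** The number of parts is a power of $2$ and is $k^{O(1)}\le\delta^{-1}$. Using $q$ separate labels in each part makes $G_k$ balanced with $\chi_k\le\delta^{-1}\chi_mL\le\delta^{-10}\chi_m$. We have $\chi_m\le\delta^{-40}$, $L\le\delta^{-9}$ and $2(\log|G_m|+1)\le\delta^{-1}$. Hence
$$|G_k|/|G_m|\le\delta^{-1}\cdot\delta^{-9}\cdot(\delta^{-59})^3\cdot(\delta^{-49})^3\le\delta^{-400}.$$
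This proves (2).

**Cliques.** A clique of $\Gamma$ with at most one vertex in each part projects to a clique of $F$, so it has at most $k$ vertices.

Suppose that a clique of $\Gamma$ has two vertices in $Z_x$. Their second coordinates differ by a nonzero multiple of $e_y$ for some $y\in D(x)$. By (4), a common neighbour in another part $Z_z$ requires $e_y(z)=0$, that is, $z=y$. So the clique lies in $Z_x\cup Z_y$. For even $k$, it has at most $2m=k$ vertices. For odd $k$, we have $x\notin D(y)$, so by the same argument it has at most one vertex in $Z_y$. It then has at most $m+1=k$ vertices.

Finally, consider a clique that uses one of the complete joins added in the last step. It lies within the two joined parts; for even $k$ this holds because $H$ is triangle-free. So it also has at most $k$ vertices, and $G_k$ is $K_{k+1}$-free.

### 3.2. The Ramsey property

Suppose that $\Delta$ has density at most $\delta$ and that $G_k-\Delta$ has a red-blue colouring with no monochromatic $K_k$. Put
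$$\beta=\frac1{10|F|^3},\qquad \rho=\frac{\beta^2}2 .$$
As $\rho\ge k^{-O(1)}$ and $M$ is large, we have $\rho^{1600k}\ge2\delta$. Call $A\subseteq X\setminus\Delta$ *red-rich in $X$* if every subset of $A$ with at least $\delta|X|$ vertices contains a red $K_m$. Every definition and claim for red has a blue counterpart.

The first claim is the dependent random choice argument from Ramsey–Turán theory [12, 7].

**Claim A.** Let $k$ be even. Let $X,X'$ be disjoint vertex sets of the same size $n\ge1/\delta$, and let $A$ and $B$ be red-rich in $X$ and $X'$ respectively. Then there are fewer than $\rho n^2$ red edges between $A$ and $B$.

*Proof.* Suppose not. Choose $s=1600k$ independent uniform vertices of $X'$. Let $A'$ consist of the vertices of $A$ whose red neighbourhood in $B$ contains all of them. By convexity, $\mathbb E|A'|\ge\rho^sn\ge2\delta n$.

Call an $m$-set *bad* if it has fewer than $\delta n$ common red neighbours in $B$. Since $n\le\delta^{-1600}$, the expected number of bad subsets of $A'$ is at most $n^m\delta^s\le1$. So for some choice, deleting one vertex from each bad set leaves at least $2\delta n-1\ge\delta n$ vertices. These contain a red $K_m$, and its common red neighbourhood in $B$ contains another. Together they form a red $K_k$, a contradiction. ∎

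**Cores.** Let $\ell$ be a line carrying a copy of $\Omega$. Starting from $\ell\setminus\Delta$, repeatedly remove sets of at least $\delta N$ vertices that contain no red $K_m$. What remains is the *red core* of $\ell$, and it is red-rich in $\ell$. Define the blue core by the same process, starting again from $\ell\setminus\Delta$.

Each process removes at most $1/\delta$ sets. A set removed for red and a set removed for blue intersect in fewer than $\delta^3N$ vertices, by (3). Therefore

> **(5)** at most $\delta N$ vertices of $\ell\setminus\Delta$ lie in neither core.

Call a part $Z_x$ *mixed* if there are $y,y'\in D(x)$ such that at least $\beta|Z_x|$ of its vertices lie both in the red core of their $y$-line and in the blue core of their $y'$-line. By averaging over lines, the set of these vertices is both red-rich and blue-rich in $Z_x$.

**Claim B.** Some copy of $\Gamma$ in the construction has no mixed part.

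*Proof.* Let $k$ be odd, and suppose that $Z_x$ is mixed. Any vertex of the nonempty set $Z_x'\setminus\Delta$ sends at least $\beta|Z_x|/2\ge\delta|Z_x|$ edges of one colour to the set that is rich in both colours. This gives a monochromatic $K_{m+1}=K_k$.

Let $k$ be even, and suppose that every copy has a mixed part. Some $x$ is mixed in at least a $1/|F|$ fraction of the copies, and hence in two copies that are adjacent in $H$. The two sets that are rich in both colours are completely joined. One colour has at least $\beta^2|Z_x|^2/2$ edges between them, contrary to Claim A. ∎

Work in such a copy of $\Gamma$. Call a vertex of $Z_x\setminus\Delta$ *red-good* if it lies in the red core of its $y$-line for every $y\in D(x)$. By (5) and the absence of mixed parts, the vertices that are neither red-good nor blue-good have density in $Z_x$ at most
$$k^{O(1)}\delta+|F|\delta+|F|^2\beta\le\frac1{5|F|}.\tag{6}$$
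Here the first term accounts for $\Delta$.

Call an edge between two parts *exceptional* if it is red with both ends red-good, or blue with both ends blue-good. At most a $2\rho$ fraction of the edges of each block are exceptional. For even $k$, this is Claim A applied to the cores of the two lines. For odd $k$, one of the two lines carries a copy of $\Omega$. Every undeleted vertex of the other line has fewer than $\delta N\le\rho N$ red neighbours in its red core, since there is no red $K_{m+1}$. The same holds for blue.

We now choose one vertex from each part by a symmetric polynomial, as in Blom's key distribution scheme [4]. Let
$$p(s,t)=a_0+a_1(s+t)+a_2st,$$
with $a_0,a_1,a_2$ independent and uniform in $\mathbb F_q$. For each $x$, choose $w_x=(v,u)\in Z_x$ with $u(t)=p(x,t)$, taking $v$ and $u_2$ uniformly and independently. Each $w_x$ is uniform in $Z_x$.

For $x\ne y$, the map $p\mapsto(p(x,\cdot),p(y,\cdot))$ is injective. It is therefore a bijection onto the $q^3$ pairs of affine functions that satisfy (4). So for each edge $xy$ of $F$, the pair $w_xw_y$ is a uniformly random edge between $Z_x$ and $Z_y$.

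By (6), with probability at least $1-\frac15-\rho|F|^2>0$, every $w_x$ is red-good or blue-good and no edge $w_xw_y$ is exceptional. Fix such an outcome. By symmetry, we may assume that at least half of the $w_x$ are red-good. By the choice of $F$, some $k$ of these form a clique. None of its edges is exceptional, so they are all blue. This contradiction proves Proposition 6 and Theorem 1. ∎

## 4. Any number of colours

With three or more colours, it is not enough to make one colour sparse. We use an Erdős–Szekeres-type induction that lowers the target clique size of each colour in turn, as was done for induced Ramsey numbers in [2]. Each step divides one target by a large constant $a$, at a cost that essentially depends only on $r$.

Fix $r\ge2$ and $a\ge3$, and let $k$ be large in terms of them. Constants in $O_a(\cdot)$ depend only on $a$ and $r$. By [9], there is a $K_{a+1}$-free graph $T$ with $T\to(K_a)_r$. Add isolated vertices so that $|T|$ is a power of $2$, and order $V(T)$.

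The following lemma is due to Souza [11]. We include a short proof.

**Lemma 7.** There is $C_T=O_a(1)$ with the following property. If $n\ge2^{C_Tt}$, then in every $r$-colouring of $T[n]$ there are a $K_a$ in $T$ and $t$-subsets of its $a$ clusters such that all edges between these subsets have the same colour.

*Proof.* Choose $2t$ independent uniform vertices from each cluster, and process the edges of $T$ one at a time. When processing $xy$, condition on the earlier pairs of samples being monochromatic with specified colours, and on all samples other than those at $x$ and $y$. These two samples are then independent uniform samples from two fixed sets. Some colour has density at least $1/r$ between the sets. By two applications of convexity, the pair is monochromatic with probability at least $r^{-4t^2}$.

So all pairs are monochromatic with probability at least $r^{-4t^2e(T)}$. Some sample has fewer than $t$ distinct vertices with probability at most $|T|(t^2/n)^t$, which is smaller if $C_T$ is large. Now apply $T\to(K_a)_r$. ∎

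### 4.1. The induction hypothesis

Let $\mathbf m=(m_1,\dots,m_r)$ with $1\le m_c\le k$, and let $1/\varepsilon\ge2$ be a power of $2$. A *list of colour $c$* in a graph $G$ is a nonempty finite indexed family $\mathcal P$ of partitions of $V(G)$ whose cells induce $K_{m_c+1}$-free graphs. Given an $r$-colouring, a vertex set is *free* for an entry $P\in\mathcal P$ if its intersection with each cell of $P$ contains no $K_{m_c}$ of colour $c$.

An *$(\mathbf m,\varepsilon)$-system* is a $K_{k+1}$-free graph with a finite collection of lists that has the following property.

> **(★)** Take any $r$-colouring. For each entry $P$ of each list, let $S(P)$ be a union of $1/\varepsilon$ sets that are free for $P$. Then all but at most an $\varepsilon$ fraction of the vertices $w$ have a list $\mathcal P$ with $\Pr_{P\in\mathcal P}(w\in S(P))\le\varepsilon$.

If some $m_c=1$, then a single vertex with one list of colour $c$ is a system, because its free sets are empty. If $\mathbf m=(k,\dots,k)$, then the graph of a system is Ramsey for $K_k$: otherwise we could take every $S(P)$ to be the whole vertex set.

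### 4.2. Directions and plans

Call a positive integer *regular* if it is $1$ modulo $a-1$. Every target $m_c$ will be regular or equal to $k$. Suppose that all $m_c\ge2$. For each colour $c$, we define a set $J_c$ of *directions*. A direction $j$ has a regular *weight* $b_j<m_c$ and a set $U_j(x)\subseteq V(T)\setminus\{x\}$ for each $x\in V(T)$.

**Ordinary directions, when $m_c<k$.** Write $m_c=1+(a-1)n$, and put
$$b=1+(a-1)\lfloor (n-1)/a\rfloor,\qquad b'=m_c-(a-1)b .$$
Both numbers are regular, and $b\le b'\le m_c/a+a^2$. There are two directions. The first has weight $b$ and $U_j(x)=V(T)\setminus\{x\}$. The second has weight $b'$ and $U_j(x)=\{x':x'<x\}$.

**Initial directions, when $m_c=k$.** Let $u\in\{2,\dots,a\}$ satisfy $u\equiv k\pmod{a-1}$. Fix, once and for all, regular $k_1,\dots,k_u$ that sum to $k$ and differ from each other by less than $a$. For each clique $x_1<\dots<x_u$ of $T$ and each $i$, there is a direction of weight $k_i$. It has $U_j(x_i)=\{x_h:h\ne i\}$, and all its other sets $U_j(x)$ are empty.

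Let $J$ be the disjoint union of the $J_c$. A *plan* is a clique $K$ of $T$ with $|K|\ge2$, together with directions $j(x)$ assigned to some vertices $x\in K$, such that $K\setminus\{x\}\subseteq U_{j(x)}(x)$. Its *weight* is the sum of the $b_{j(x)}$, with each unassigned vertex counting $1$.

**Lemma 8.**

1. Every plan has weight at most $k$.
2. Every plan that uses only directions in $J_c$ has weight at most $m_c$.
3. For each $c$, every $K_a$ in $T$ contains a plan of weight $m_c$ in which every vertex is assigned a direction in $J_c$.

*Proof.* Let $k^*=\max k_i\le k/u+a$. Every target below $k$ that arises is at most $k^*$. So ordinary weights are at most $k^*/a+a^2\le\min k_i$, and a plan without initial directions has weight at most $k^*+a^3\le k$.

A plan with an initial direction lies inside the corresponding $u$-clique. If it omits a vertex of that clique, its weight is at most $(u-1)k^*\le k$. Otherwise its $i$th vertex has weight at most $k_i$. This proves (1), and also (2) when $m_c=k$.

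When $m_c<k$, only the last vertex of a plan can use the second direction. The weight is then at most $(a-1)b+b'=m_c$.

For (3), use the first $u$ vertices of the $K_a$ if $m_c=k$. Otherwise use all $a$ vertices, with the second direction at the last one and the first direction elsewhere. ∎

### 4.3. Construction

We construct an $(\mathbf m,\varepsilon)$-system. Put
$$\eta=\varepsilon^{2r+4},\qquad L=\eta^{-4},\qquad \delta=L^{-3}=\varepsilon^{\kappa},\quad\text{where }\kappa=12(2r+4).$$
For $j\in J_c$, let $G_j$ be the recursively constructed system with parameter $\delta$ whose target vector is $\mathbf m$ with $m_c$ replaced by $b_j$. Call its lists of colour $c$ *lower lists*. Let $\chi$ be the largest chromatic number of the $G_j$, and fix labellings $i_j:V(G_j)\to\mathbb Z_\chi$.

**The base graph.** Let $W=T^*$ be given by Lemma 4 with this $L$, so that $|W|=O_a(L^7)$. An *option* is a tuple $o=(o_j)_{j\in J}$, where $o_j$ is an entry of a lower list of $G_j$. Apply Lemma 3 to one copy of $W$ for each option, using injective labellings and the smallest possible binary field. Call the result $W^\#$.

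For each option $o$, the copies of $W$ with option $o$ partition $V(W^\#)$. Each edge of $W^\#$ lies in one copy of $W$, which determines its option. Within that copy it lies in one copy of $T[L]$, which gives its two ends *roles* in $V(T)$. Each clique with at least two vertices lies in a single such copy of $T[L]$. For $p\in V(W^\#)$, write $\tau(p)$ for its coordinate in $V(W)$.

**A small family of functions.** Identify a function $\phi:V(W)\to\mathbb Z_\chi$ with the subset $\{(\tau,\phi(\tau))\}$ of $V(W)\times\mathbb Z_\chi$. A *test* is a condition on $\phi$ of one of the following kinds, where $h\le|W|$.

- For a given subset $X$ of $V(W)\times\mathbb Z_\chi$: $|\phi\cap X|<h$.
- For a given graph on $V(W)\times\mathbb Z_\chi$ and at most $a$ given disjoint subsets $X_i$: the sets $\phi\cap X_i$ contain $h$-subsets that are pairwise completely joined.

There are $2^{O_a(|W|^2\chi^2)}$ tests. By Hoeffding's inequality, there is a multiset $\Phi$ of $O_a(L^2|W|^2\chi^2)$ functions such that, for every test,
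$$\Pr_{\phi\in\Phi}(\text{test holds})\le\Pr_{\phi\text{ uniform}}(\text{test holds})+1/L.\tag{7}$$

**The graph $G$.** Its vertices are the tuples
$$w=\big(p,\ (v_j)_{j\in J},\ (y_j)_{j\in J},\ (z_c)_{c\le r},\ (\lambda_{j,x})_{j\in J,\,x\in V(T)}\big)$$
with $p\in V(W^\#)$, $v_j\in V(G_j)$, $y_j,z_c\in\mathbb Z_\chi$ and $\lambda_{j,x}\in\Phi$. A *$j$-line* is obtained by varying $v_j$ and fixing all other coordinates. Place a copy of $G_j$ on every $j$-line.

Next, suppose that $pp'$ is an edge of $W^\#$ with option $o$ and roles $x,x'$. Join $w$ to $w'$ if the following three conditions hold for every $j\in J$:

- $v_j$ and $v'_j$ lie in the same cell of $o_j$;
- if $x'\notin U_j(x)$, then $i_j(v_j)+y_j=\lambda'_{j,x}(\tau(p))$;
- if $x\notin U_j(x')$, then $i_j(v'_j)+y'_j=\lambda_{j,x'}(\tau(p'))$.

There are no other edges.

**The lists.** There are two kinds.

*Inherited lists.* Each list of $G_j$ that is not a lower list gives a list of $G$ of the same colour. Each of its partitions is applied separately inside every $j$-line.

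*New lists.* There is a list of colour $c$ for each choice of lower lists $(\mathcal P_j)_{j\in J_c}$. Its entries are indexed by choices of $o_j\in\mathcal P_j$ for $j\in J_c$, together with a function $\sigma_c\in\Phi$. The cell of $w$ is determined by the cells of $o_j$ containing $v_j$, for $j\in J_c$, and by the value
$$h_c(w)=z_c+\sum_{j\notin J_c}i_j(v_j)-\sigma_c(\tau(p)).\tag{8}$$

**Cliques.** A clique on which $p$ is constant lies in one line, so it has at most $k$ vertices.

Any other clique projects to a clique of $W^\#$ with a single option $o$. The roles of this projection form a clique $K$ of $T$. Suppose that at least two vertices lie over the role $x$. They lie in one $j$-line and in one cell of $o_j$, so there are at most $b_j$ of them. They have different values of $i_j(v_j)+y_j$, which forces $K\setminus\{x\}\subseteq U_j(x)$. So the size of the clique is at most the weight of a plan. By Lemma 8(1), $G$ is $K_{k+1}$-free.

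Now take a cell in a new list of colour $c$. By (8), it contains no edge of a $j$-line with $j\notin J_c$. A clique in this cell that lies in one $j$-line with $j\in J_c$ has at most $b_j\le m_c$ vertices. Every other clique in it has at most $m_c$ vertices, by Lemma 8(2). So the new lists have $K_{m_c+1}$-free cells. The inherited lists satisfy the corresponding condition by induction.

### 4.4. Size and choice of parameters

Start the recursion at $(k,\dots,k)$ with $\varepsilon=2^{-E}$. The recursion tree does not depend on $E$, and its depth is
$$D\le r\log_ak+O_a(1).$$
Each node has at most $2r$ ordinary children and $O_a(1)$ initial children, and a path has at most $r$ initial steps. So there are $O_a((2r+1)^d)$ nodes at depth $d$.

At depth $d$ the parameter is $2^{-\kappa^dE}$. The pair $\big(\tau(p),\sum_ji_j(v_j)\big)$ is a labelling of $G$, so $\chi(G)\le\chi|W|$. Hence $\log(\chi L)=O_a(\kappa^DE)$ at every node.

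Let $\Pi$ be the number of lists of $G$, and let $\Lambda$ be the total number of their entries. Define $\Pi_j$ and $\Lambda_j$ similarly for $G_j$. There are at most $\prod_j\Lambda_j$ options, so the construction gives
$$\log\Pi\le\sum_j\log\Pi_j+O_a(1),$$
$$\log(|G|\Lambda)\le4\sum_j\log(|G_j|\Lambda_j)+O_a(\log(\chi L)).$$
Put $\Theta=4(2r+1)\kappa$, which depends only on $r$. Summing over the tree, at every node we have
$$\sum_j\log\Pi_j=O_a(\Theta^D),\qquad \log|G|=O_a(\Theta^DE).\tag{9}$$

At each non-leaf node, put
$$t_0=\Big\lceil\frac{k\log(|G|+1)}{\log L}\Big\rceil+1,\qquad t=2^at_0 .$$
Since $\log L\ge E$, we have $t=O_a(k\Theta^D)$. None of the implied constants depends on $E$. We can therefore choose $E=Ak\Theta^D$, with $A=A(a,r)$ a large integer, so that at every such node
$$\prod_j\Pi_j\le1/\varepsilon,\qquad \eta L/2\ge2^{C_Tt},\tag{10}$$
and $1/\varepsilon$ exceeds every constant $O_a(1)$ that appears below.

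Once (★) is proved, (9) gives
$$\log f(k;r)=O_a(k\Theta^{2D})=O_a\big(k^{1+2r\log\Theta/\log a}\big).$$
Taking $a$ large then proves Theorem 2. The finitely many small values of $k$ are absorbed into the constant.

### 4.5. Proof of (★)

Fix a colouring and sets $S(P)$. Let $Y$ be the set of vertices $w$ with $\Pr_{P\in\mathcal P}(w\in S(P))>\varepsilon$ for every list $\mathcal P$ of $G$. Suppose, for a contradiction, that $Y$ has density greater than $\varepsilon$.

**Step 1: cores.** Let $j\in J_c$, and let $o_j$ be an entry of a lower list of $G_j$. In each cell $X$ of $o_j$ in each $j$-line, repeatedly remove sets of at least $\delta|X|$ vertices with no $K_{b_j}$ of colour $c$. Let $R_j(o_j)\subseteq V(G)$ be the union of the remainders. Then:

> **(11)** Every subset of $X\cap R_j(o_j)$ with at least $\delta|X|$ vertices contains a $K_{b_j}$ of colour $c$.

In each $j$-line, the complement of $R_j(o_j)$ is a union of $1/\delta$ sets that are free for $o_j$.

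Apply (★) for $G_j$ in every $j$-line. Use these complements for the lower lists. For the other lists, use the restrictions of the sets $S(P)$ of the corresponding inherited lists. For a vertex of $Y$, the list supplied by (★) must be a lower list.

So, outside a set of density at most $|J|\delta\le\varepsilon/2$, each $w\in Y$ has lower lists $(\mathcal P_j)_{j\in J}$ with
$$\Pr_{o_j\in\mathcal P_j}\big(w\notin R_j(o_j)\big)\le\delta\quad\text{for all }j.$$
By (10), a single choice of these lists works on a set $Y'\subseteq Y$ of density at least $\varepsilon^2/2$. Fix that choice.

**Step 2: a common free set.** Choose all $o_j\in\mathcal P_j$ and all $\sigma_c\in\Phi$ independently and uniformly. They determine independent partitions $P_1,\dots,P_r$, where $P_c$ is uniform in a new list of colour $c$. Independently for each $c$, let $I_c$ be a random one of the $1/\varepsilon$ free sets that make up $S(P_c)$. Denote all these choices by $\mathcal D$. Put $R_j=R_j(o_j)$ and
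$$I=\bigcap_cI_c\cap\bigcap_jR_j .$$
For an independent uniform vertex $w$ of $G$,
$$\Pr(w\in I)\ge\frac{\varepsilon^2}2\,(\varepsilon^r-|J|\delta)\,\varepsilon^r\ge\eta/\varepsilon .\tag{12}$$

The *frame* $\xi$ of $w$ consists of:

- the copy of $W$ with option $o$ that contains $p$;
- the cells $A_j$ of $o_j$ that contain $v_j$;
- the values $h_c=h_c(w)$;
- the functions $\lambda_{j,x}$.

Given $o$, these items are independent of each other and of the rest of $\mathcal D$, because the $z_c$ are uniform. Given $\mathcal D$ and $\xi$, the coordinates $\tau(p)\in V(W)$, $v_j\in A_j$ and $y_j\in\mathbb Z_\chi$ are independent and uniform, and they determine $w$.

Say that a role $x'$ *holds* $\lambda_{j,x}$ if $x'\ne x$ and $x'\notin U_j(x)$. Let $\xi_x$ be the frame with all functions not held by $x$ forgotten. Put
$$g_x(\tau)=\Pr\big(w\in I\mid\mathcal D,\xi_x,\ \tau(p)=\tau\big).$$
The mean of $g_x$ over $V(W)$ is $\bar g_x=\Pr(w\in I\mid\mathcal D,\xi_x)$. We have $\Pr(w\in I,\ \bar g_x<\eta)\le\eta$, so (12) gives
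$$\Pr(\bar g_x\ge\eta\text{ for all }x)\ge\eta/\varepsilon-|T|\eta\ge\eta.\tag{13}$$

**Step 3: a random blow-up of $T$.** Keep $\mathcal D$ and $\xi$. Independently choose a uniform copy of $T[L]$ from the family defining $W$, with clusters $C_x$. For each $x$ and each $\tau\in C_x$, define a vertex $w_\tau$ of $G$ as follows, making all new choices independently.

- Its coordinate $p$ is the vertex $\tau$ in the frame's copy of $W$.
- Each $v_j$ is uniform in $A_j$.
- The $\lambda$-coordinates held by $x$ are copied from the frame. The others are uniform in $\Phi$.
- Each $z_c$ is determined by (8) and the frame's value $h_c$.
- Each $y_j$ equals $\lambda_{j,x}(\tau)-i_j(v_j)$, where $\lambda_{j,x}$ is the frame's function.

By the definition of adjacency, the $w_\tau$ form a copy of $T[L]$ in $G$. From now on, $\lambda_{j,x}$ always denotes the frame's function. We bound the probabilities of two kinds of bad event.

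**Step 4: the sample meets $I$ often.** Let $\mathcal A_x$ be the event that $\bar g_x\ge\eta$ but fewer than $\eta L/2$ of the vertices $w_\tau$ with $\tau\in C_x$ lie in $I$.

The role $x$ does not hold any $\lambda_{j,x}$. So these functions affect $\mathcal A_x$ only through the coordinates $y_j$. If we fix every random choice except one such function, then $w_\tau$ is determined by that function's value at $\tau$. The event is then empty or a test of the first kind. By (7), we may replace the functions $\lambda_{j,x}$, $j\in J$, one at a time by uniformly random functions, at a total cost of $|J|/L$.

After this replacement, condition on $\mathcal D$, $\xi_x$ and the copy of $T[L]$. The events $w_\tau\in I$, for $\tau\in C_x$, are then independent, with probabilities $g_x(\tau)$. Averaging over the copy and using Lemma 4(b), the fraction of these vertices in $I$ has mean squared deviation from $\bar g_x$ at most $(14|T|+1)/L$. Hence
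$$\Pr(\mathcal A_x)=O_a\big(1/(L\eta^2)\big)=O_a(\eta^2).\tag{14}$$

**Step 5: monochromatic blow-ups are unlikely.** Fix a colour $c$ and a plan $K=\{x_1,\dots,x_s\}$ as in Lemma 8(3). Let $\mathcal B$ be the event that the sets
$$\{w_\tau:\tau\in C_x\}\cap I_c\cap R_{j(x)}\qquad(x\in K)$$
contain $t$-subsets with all edges between different subsets of colour $c$.

Consider the functions $\sigma_{c'}$ for $c'\ne c$ and $\lambda_{j(x),x}$ for $x\in K$. Neither $I_c$ nor any $R_j$ depends on them. By the definition of a plan, no role in $K$ holds any of these $\lambda_{j(x),x}$. So, for $\tau$ in a cluster of $K$, each of these functions affects $w_\tau$ only through its value at $\tau$. With all other choices fixed, $\mathcal B$ is therefore a test of the second kind. By (7), we may replace all these functions by uniformly random ones, at a total cost of at most $(r+a)/L$.

After this replacement, let $x\in K$ and $\tau\in C_x$. The only other coordinates of $w_\tau$ that depend on $v_{j(x)}$ are $y_{j(x)}$ and the $z_{c'}$ with $c'\ne c$. Each of them now contains its own independent uniform summand.

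Condition on $o$, $P_c$, $I_c$, the cells $A_j$, the copy of $T[L]$, and all coordinates of these $w_\tau$ except $v_{j(x)}$. The $w_\tau$ are then independent. Each is uniform in the set $X_\tau$ obtained by varying $v_{j(x)}$ over $A_{j(x)}$. Each $X_\tau$ is a cell of the kind considered in (11), and all the $X_\tau$ lie in a single cell of $P_c$.

Put $t_i=2^{a-i}t_0$, so that $t_0\le t_i\le t$ and $\sum_{h>i}t_h<t_i$. If $\mathcal B$ holds, choose index sets $B_i\subseteq C_{x_i}$ of size $t_i$ from the witnessing subsets. We try to choose cliques $Q_1,\dots,Q_s$ of colour $c$ in order.

At step $i$, let $N_i$ be the set of vertices of $I_c\cap R_{j(x_i)}$ that are joined in colour $c$ to every vertex of
$$Q_1\cup\dots\cup Q_{i-1}\cup\{w_\tau:\tau\in B_{i+1}\cup\dots\cup B_s\}.$$
By the earlier choices, $w_\tau\in N_i$ for every $\tau\in B_i$. If $|N_i\cap X_\tau|\ge\delta|X_\tau|$ for some $\tau\in B_i$, use (11) to choose $Q_i\subseteq N_i\cap X_\tau$ of size $b_{j(x_i)}$.

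If every step succeeds, the $Q_i$ together form a $K_{m_c}$ of colour $c$ in $I_c$, inside one cell of $P_c$. This is impossible, because $I_c$ is free.

So some step $i$ fails. Then each $w_\tau$ with $\tau\in B_i$ lies in a subset of $X_\tau$ of density less than $\delta$. These subsets are determined by the set $Q_1\cup\dots\cup Q_{i-1}$, which has at most $k$ vertices, and by the sample points indexed by $B_{i+1},\dots,B_s$. Those points are independent of the points indexed by $B_i$. A union bound over $i$, over the set of at most $k$ vertices, and over $B_i,\dots,B_s$ gives probability at most
$$\sum_{i=1}^s(|G|+1)^kL^{2t_i}\delta^{t_i}\le a(|G|+1)^kL^{-t_0}\le a/L .$$
Including the cost of the replacements,
$$\Pr(\mathcal B)=O_a(1/L)=O_a(\eta^4).\tag{15}$$

**Conclusion.** There are $O_a(1)$ roles, colours and plans. By (13), (14) and (15), there is an outcome in which $\bar g_x\ge\eta$ for every $x$ and no bad event occurs. In this outcome, every cluster of the sampled $T[L]$ has at least $\eta L/2\ge2^{C_Tt}$ vertices in $I$.

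Lemma 7 gives a monochromatic $K_a[t]$ on these vertices, of some colour $c$. By Lemma 8(3), it witnesses an event $\mathcal B$, which is a contradiction. This proves (★) and Theorem 2. ∎
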